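\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}[theorem]{Result}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\title{Groups of homeomorphisms of the sphere with even exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a group of orientation-preserving homeomorphisms of the two-dimensional sphere, and suppose that $G$ has finite exponent $n$. The Burnside problem for the sphere asks whether $G$ must be finite when it is finitely generated. We settle this problem for every \emph{even} $n$: the group $G$ is finite, of order $n$ or $2n$. No smoothness, invariant measure or finite generation is assumed. More generally, a periodic group of homeomorphisms of the sphere is locally finite as soon as it contains an involution which has a fixed point and whose centralizer has finite exponent. The case of \emph{odd} exponent remains open. The proofs combine an inequality of Milnor--Wood type for periodic homeomorphisms of the open annulus with Shunkov's theorem on periodic groups containing an involution with finite centralizer.
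\end{abstract}

\section{Introduction}

A group is \emph{periodic} if each of its elements has finite order. If these orders are bounded, their least common multiple is the \emph{exponent} of the group. In 1902 Burnside asked whether a finitely generated periodic group, and in particular a finitely generated group of finite exponent, has to be finite. By a theorem of Schur this is true for groups of complex matrices. For abstract groups it is false. Infinite examples of large odd exponent are due to Novikov and Adian, see \cite{adian}, and those of large even exponent to Ivanov \cite{ivanov} and Lysenok \cite{lysenok}.

The same question for groups of transformations of a compact connected manifold is attributed to Ghys and to Farb; see Fisher's survey \cite{fisher}. For homeomorphisms of the circle the answer is positive by H\"older's theorem on free actions. Guelman and Liousse \cite{gl} gave a positive answer for closed orientable surfaces of genus at least $2$; see also the recent note \cite{seo}. On the sphere $S^2$ there is no fundamental group to work with, and the results in the literature carry further hypotheses. Hurtado, Kocsard and Rodr\'iguez-Hertz \cite{hkr} proved that finitely generated groups of finite exponent consisting of smooth area-preserving diffeomorphisms of $S^2$ are finite. For homeomorphisms, the closest result to ours is due to Conejeros \cite{conejeros}. He showed that a finitely generated group $G$ of orientation-preserving homeomorphisms of $S^2$ with finite exponent $n$ is finite in each of the following two cases:
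\begin{itemize}
\item[(a)] $n$ is a power of $2$;
\item[(b)] $n$ is even and $G$ preserves area.
\end{itemize}

Our first theorem solves the problem for all even exponents, and so contains both (a) and (b).

\begin{theorem}\label{thmA}
Let $G$ be a group of orientation-preserving homeomorphisms of $S^2$ whose exponent $n$ is finite and even. Then $G$ is finite. Moreover, $G$ is topologically conjugate to a subgroup of $SO(3)$, and $|G|\in\{n,2n\}$.
\end{theorem}

Here $n$ is the exact exponent, so that $n$ is even precisely when $G$ contains an involution. It is in fact enough to bound the orders of the elements which commute with one involution, and orientation-reversing elements may be allowed.

\begin{theorem}\label{thmB}
Let $G$ be a periodic group of homeomorphisms of $S^2$. Suppose that $G$ contains an involution $s$ which fixes some point of $S^2$ and whose centralizer $C_G(s)$ has finite exponent. Then one of the following cases occurs:
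\begin{itemize}
\item[\rm(i)] $G$ is finite;
\item[\rm(ii)] $G$ preserves a pair of points, and it has an infinite locally cyclic normal subgroup of index at most $4$.
\end{itemize}
In particular, if $G$ is finitely generated then it is finite.
\end{theorem}

These theorems do not settle the whole Burnside problem for the sphere. Odd exponents are not covered, and neither are periodic groups in which every involution commutes with elements of arbitrarily large order. For finite exponent, what is left is described by the following corollary.

\begin{corollary}\label{corC}
Suppose that $G$ is an infinite group of homeomorphisms of $S^2$ with finite exponent, and let $G^+$ be its orientation-preserving subgroup. Then every involution of $G$ is fixed-point-free, $G^+$ has odd exponent, and the centralizer in $G^+$ of every non-trivial element of $G^+$ is a finite cyclic group. Any two non-commuting elements of $G^+$ generate an infinite group.
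\end{corollary}

The proofs have a topological and an algebraic part. As in \cite{conejeros}, attention is directed to the centralizer of an involution. If the involution preserves orientation, this centralizer acts on the open annulus obtained by removing the two fixed points. Each periodic homeomorphism of the annulus which preserves orientation and ends has a rotation number. In the presence of an invariant probability measure on the annulus, the rotation number is an average displacement and hence is additive. Without such a measure even approximate additivity needs a proof, since the Euler class of groups of homeomorphisms of the plane is unbounded in general; see Bestvina's example in \cite{calegari04}. We prove that on a periodic group the rotation number is additive up to an absolute constant, and that the error vanishes when the exponent is finite. The centralizer is therefore finite. The algebraic part consists of passing from the centralizer to the whole group by means of a deep theorem of Shunkov \cite{shunkov}.

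The plan of the paper is the following.

Section \ref{secback} fixes notation and states the results from plane topology and from group theory that are used later.

Section \ref{secann} deals with groups fixing two points. Its main step is Lemma \ref{lemest}, which reads off the rotation number, up to a bounded error, from a suitable intersection point of a curve with its image. The inequality of Milnor--Wood type is Lemma \ref{lemmw}, and the conclusion is Proposition \ref{propann}.

Section \ref{secinv} treats centralizers of involutions and locally finite groups; see Lemmas \ref{lemcent} and \ref{lemlf}.

Theorems \ref{thmA} and \ref{thmB} and Corollary \ref{corC} are proved in Section \ref{secproof}. The examples in Section \ref{secex} show what each step contributes and where the method stops.

\section{Background and Preliminary Results}\label{secback}

We write $\Homeo(S^2)$ for the group of all homeomorphisms of $S^2$ and $\Homeo^+(S^2)$ for the subgroup of those which preserve orientation. For $G\le\Homeo(S^2)$ we put $G^+=G\cap\Homeo^+(S^2)$. Maps are composed from right to left. The closure and the boundary of a set $X$ are $\overline X$ and $\partial X$. A group is \emph{locally finite}, or \emph{locally cyclic}, if all its finitely generated subgroups are finite, or cyclic, respectively.

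\begin{result}[The Brouwer--Ker\'ekj\'art\'o--Eilenberg theorem; see \cite{ck,kolev}]\label{resker}
Every finite subgroup of $\Homeo(S^2)$ is conjugate in $\Homeo(S^2)$ to a subgroup of $O(3)$. In particular:
\begin{itemize}
\item[\rm(i)] a non-trivial element of finite order in $\Homeo^+(S^2)$ is conjugate to a rotation, and it has exactly two fixed points;
\item[\rm(ii)] the fixed point set of an orientation-reversing involution is either empty or a Jordan curve;
\item[\rm(iii)] a finite subgroup of $\Homeo^+(S^2)$ is cyclic, dihedral, or isomorphic to one of ${\rm Alt}_4$, ${\rm Sym}_4$, ${\rm Alt}_5$; if it fixes a point then it is cyclic.
\end{itemize}
\end{result}

The elementary abelian group of order $4$ is counted among the dihedral groups.

Two classical facts of plane topology are needed.

\begin{result}[The Schoenflies theorem for arcs; see \cite{moise}]\label{resarc}
Let $P$ and $Q$ be the two poles of $S^2$. Every simple arc with end points $P$ and $Q$ is mapped onto a meridian by some element of $\Homeo^+(S^2)$ fixing $P$ and $Q$.
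\end{result}

\begin{result}[Brouwer's theorem on complementary domains; see \cite{newman}]\label{resbd}
If $K$ is a compact connected subset of $S^2$, then every connected component of $S^2\setminus K$ has connected boundary.
\end{result}

From group theory we use the following theorem.

\begin{result}[Shunkov's theorem \cite{shunkov}]\label{resshu}
A periodic group containing an involution with finite centralizer is locally finite.
\end{result}

\section{Groups of finite exponent fixing two points}\label{secann}

The aim of this section is the following proposition, in which the parity of the exponent plays no role.

\begin{proposition}\label{propann}
A subgroup of $\Homeo^+(S^2)$ which has finite exponent and fixes two distinct points is cyclic.
\end{proposition}

In Lemmas \ref{lemtau}--\ref{lemmw}, $H$ denotes any periodic subgroup of $\Homeo^+(S^2)$ fixing two distinct points $P$ and $Q$. The bound on the orders is only used at the end of the section.

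After a conjugation, $P$ and $Q$ are the north and the south pole. Identify $S^2\setminus\{P,Q\}$ with $(\R/\Z)\times\R$ so that the first coordinate is the longitude, and the second is a function of the latitude which tends to $+\infty$ at $P$ and to $-\infty$ at $Q$. Let
$$\pi:\R^2\to S^2\setminus\{P,Q\}$$
be the universal cover. Its deck group is generated by $z:(u,v)\mapsto(u+1,v)$. An element of $\Homeo^+(S^2)$ fixing $P$ and $Q$ acts trivially on the fundamental group of the annulus, so its lifts to $\R^2$ commute with $z$.

By a \emph{chart} we mean such a lift, written as a pair of real functions $(\varphi,h)$ on $\R^2$. Thus
$$\varphi\circ z=\varphi+1,\qquad h\circ z=h,$$
and $h(x)$ tends to $+\infty$ or $-\infty$ as $\pi(x)$ tends to $P$ or $Q$, respectively. Adding constants to $\varphi$ and $h$ gives another chart.

Let $\widetilde H$ be the group of all lifts of the elements of $H$. Then $z$ is central in $\widetilde H$, and $\widetilde H/\langle z\rangle\cong H$. For $f\in\widetilde H$ there are integers $r\geq1$ and $m$ with $f^r=z^m$. The rational number
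$$\tau(f)=m/r$$
does not depend on their choice. It is the translation number of $f$.

\begin{lemma}\label{lemtau}
Let $f,g\in\widetilde H$ and $j\in\Z$. Then the following hold.
\begin{itemize}
\item[\rm(i)] $\tau(f^j)=j\tau(f)$, $\tau(gfg^{-1})=\tau(f)$ and $\tau(fz^j)=\tau(f)+j$.
\item[\rm(ii)] There is a chart $(\varphi,h)$ with $\varphi\circ f=\varphi+\tau(f)$ and $h\circ f=h$.
\item[\rm(iii)] $\tau(f)\in\Z$ if and only if $f\in\langle z\rangle$.
\end{itemize}
\end{lemma}
\begin{proof}
Claim (i) is immediate since $z$ is central. Claim (ii) is clear for $f\in\langle z\rangle$. Otherwise, by (i) of Result \ref{resker}, some homeomorphism conjugates the image of $f$ in $H$ to a non-trivial rotation, and it takes $P$ and $Q$ to the ends of the axis. After composing with an element of $O(3)$, this homeomorphism fixes $P$ and $Q$ and preserves orientation. Any of its lifts is a chart with $\varphi\circ f=\varphi+t$ and $h\circ f=h$ for a real number $t$. From $f^r=z^m$ we get $t=m/r$. This proves (ii), and (iii) follows from (ii).
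\end{proof}

A chart as in (ii) is said to be \emph{adapted} to $f$.

Now let $(\varphi,h)$ be an arbitrary chart, and put
$$U=\{h>0\},\qquad L=\{h=0\}.$$
Then $\gamma=\pi(L)$ is a Jordan curve separating $P$ from $Q$, and $D=\pi(U)\cup\{P\}$ is the open disc bounded by $\gamma$ which contains $P$. For $f\in\widetilde H$, let $\gamma'$ and $D'$ be the images of $\gamma$ and $D$ under the element of $H$ covered by $f$. Following a classical device of Ker\'ekj\'art\'o, see \cite{ck}, we consider the connected component $B$ of $D\cap D'$ which contains $P$. Define
$$E_f=\pi^{-1}(B\setminus\{P\}),\qquad X_f=\overline{E_f}\cap L\cap f(L).$$
Observe that $E_f$ is an open subset of $U\cap f(U)$. Observe also that, for a given chart, $E_f$ and $X_f$ depend on $f$ only through the set $f(U)$.

\begin{lemma}\label{lemcorner}
The set $E_f$ is connected, and $X_f$ is not empty.
\end{lemma}
\begin{proof}
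For large $c$, the connected $z$-invariant set $\{h>c\}$ is contained in $E_f$. The open set $B\setminus\{P\}$ is path connected. Lifting paths, we see that every point of $E_f$ is joined to $\{h>c\}$ inside $E_f$. Hence $E_f$ is connected.

Next we show that $\gamma$ meets $\gamma'$. Suppose not. Both curves separate $P$ from $Q$, so either $\overline{D'}\subset D$ or $\overline D\subset D'$. Then an element of $H$ maps $D$ onto a proper subset of itself, which is impossible for a map of finite order.

Therefore $\gamma\cup\gamma'$ is compact and connected, and $B$ is the component of its complement containing $P$. By Result \ref{resbd}, $\partial B$ is a connected subset of $\gamma\cup\gamma'$. Assume that $\partial B$ misses $\gamma$. Then $\partial B\subseteq\gamma'$, so $B$ is open and closed in $D'$. This gives $B=D'$ and $\partial B=\gamma'$, although $\gamma'$ meets $\gamma$. Hence $\partial B$ meets $\gamma$, and for the same reason it meets $\gamma'$.

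The non-empty closed sets $\partial B\cap\gamma$ and $\partial B\cap\gamma'$ cover the connected set $\partial B$, so they have a common point. Since $\pi^{-1}(\gamma)=L$ and $\pi^{-1}(\gamma')=f(L)$, every lift of this point lies in $X_f$.
\end{proof}

In the next lemma the chart is not assumed to be adapted to $f$.

\begin{lemma}\label{lemest}
For every $x\in X_f$,
$$|\varphi(x)-\varphi(f^{-1}(x))-\tau(f)|\le 6.$$
\end{lemma}
\begin{proof}
Take a second chart $(\psi,k)$ which is adapted to $f$. The function $k$ is continuous and $z$-invariant, so it attains its maximum on $L$ at some point $w_0$. Adding a constant to $\varphi$ does not affect the statement. Hence we may assume that
$$\varphi(w_0)=\psi(w_0)=k(w_0)=0.$$
Put $W=\{k>0\}$. This set is connected, misses $L$, and contains all points lying over a small punctured neighbourhood of $P$. Therefore $W\subseteq U$. Since $f(W)=W$, we also have $W\subseteq f(U)$, and hence $W\subseteq E_f$.

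Consider the union of two rays starting at $w_0$,
$$\sigma=\{\varphi=0,\ h\le0\}\cup\{\psi=0,\ k\ge0\}.$$
The map $\pi$ is injective on each ray. The first ray is disjoint from the $z$-invariant set $U$, while the second lies in $U$ apart from $w_0$. So $\pi(\sigma)\cup\{P,Q\}$ is a simple arc from $Q$ to $P$. By Result \ref{resarc}, there is a chart whose first coordinate $\omega$ satisfies $\omega^{-1}(0)=\sigma$. Then, for every $j\in\Z$,
\begin{equation}\label{eqlevel}
\omega^{-1}(j)=z^j(\sigma)=\{\varphi=j,\ h\le0\}\cup\{\psi=j,\ k\ge0\}.
\end{equation}
The function $\omega$ has the following three properties.
\begin{itemize}
\item[(A)] $|\omega-\varphi|\le1$ on $L$.
\item[(B)] $|\omega-\psi|\le1$ on $\overline W$.
\item[(C)] If $Y$ is a connected subset of $U\setminus\overline W$, then $|\omega(y)-\omega(y')|\le1$ for all $y,y'\in\overline Y$.
\end{itemize}
Indeed, by (\ref{eqlevel}), $\omega$ takes no integer value on the connected set $\{j<\varphi<j+1,\ h=0\}$, and it takes both values $j$ and $j+1$ on the closure of this set. So $j\le\omega\le j+1$ on that closure, and (A) follows. The same argument for the connected sets $\{j<\psi<j+1,\ k>0\}$ gives (B). Finally, (\ref{eqlevel}) shows that $\omega$ takes no integer value on $U\setminus\overline W$, whence (C).

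Define a continuous function on $\R^2$ by
$$\Delta(y)=\omega(y)-\omega(f^{-1}(y))-\tau(f).$$
The set $\overline W$ is $f$-invariant, and $\psi(y)-\psi(f^{-1}(y))=\tau(f)$. Thus (B) yields $|\Delta|\le2$ on $\overline W$.

Let $y\in E_f\setminus\overline W$, and let $Y$ be the component of the open set $E_f\setminus\overline W$ containing $y$. By Lemma \ref{lemcorner}, $E_f$ is connected. Also, $Y\ne E_f$ since $W\subseteq E_f$. So $Y$ has a boundary point $w$ in $E_f$. As $Y$ is open and closed in $E_f\setminus\overline W$, we must have $w\in\overline W$. From $E_f\subseteq U\cap f(U)$ and $f(\overline W)=\overline W$, both $Y$ and $f^{-1}(Y)$ are connected subsets of $U\setminus\overline W$. Applying (C) to each of them gives $|\Delta(y)-\Delta(w)|\le2$. Hence $|\Delta(y)|\le4$.

We have shown that $|\Delta|\le4$ on $E_f$, and therefore on $\overline{E_f}$. For $x\in X_f$, both $x$ and $f^{-1}(x)$ lie on $L$. The assertion now follows from (A).
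\end{proof}

\begin{lemma}\label{lemmw}
For all $f,a\in\widetilde H$,
$$|\tau(fa)-\tau(f)-\tau(a)|\le12.$$
\end{lemma}
\begin{proof}
Choose the chart $(\varphi,h)$ adapted to $a$. Then $a(U)=U$, so $fa(U)=f(U)$ and $X_{fa}=X_f$. By Lemma \ref{lemcorner} we may pick a point $x$ in this set. Put $t=\varphi(x)-\varphi(f^{-1}(x))$. Since $\varphi\circ a^{-1}=\varphi-\tau(a)$,
$$\varphi(x)-\varphi((fa)^{-1}(x))=\varphi(x)-\varphi(a^{-1}f^{-1}(x))=t+\tau(a).$$
Lemma \ref{lemest}, applied to $f$ and to $fa$, gives
$$|t-\tau(f)|\le6,\qquad |t+\tau(a)-\tau(fa)|\le6.$$
The claim follows by comparing these two inequalities.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propann}]
Suppose that $H$ has finite exponent $n$, and put
$$\delta=\sup_{f,a\in\widetilde H}|\tau(fa)-\tau(f)-\tau(a)|.$$
By Lemma \ref{lemmw}, $\delta$ is finite. For $f,a\in\widetilde H$ we have the identity
$$(fa)^n=f\cdot(afa^{-1})\cdot(a^2fa^{-2})\cdots(a^{n-1}fa^{-(n-1)})\cdot a^n.$$
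Let $g$ be the product of the $n$ conjugates of $f$ on the right hand side. By (i) of Lemma \ref{lemtau}, each of them has translation number $\tau(f)$. Using the definition of $\delta$ exactly $n-1$ times, we obtain
$$|\tau(g)-n\tau(f)|\le(n-1)\delta.$$
The last factor $a^n$ is a power of $z$, and so it contributes no error: by (i) of Lemma \ref{lemtau},
$$n\tau(fa)=\tau(ga^n)=\tau(g)+n\tau(a).$$
Therefore
$$n\,|\tau(fa)-\tau(f)-\tau(a)|\le(n-1)\delta.$$
Taking the supremum gives $n\delta\le(n-1)\delta$, whence $\delta=0$.

Thus $\tau:\widetilde H\to\Q$ is a homomorphism. By (iii) of Lemma \ref{lemtau}, it induces an injective homomorphism $H\to\Q/\Z$. The image is contained in the cyclic group $\frac1n\Z/\Z$.
\end{proof}

\begin{rem}
Lemmas \ref{lemtau} and \ref{lemmw} say that $\tau$ is a homogeneous quasimorphism on $\widetilde H$. The last step of the above proof is an elementary special case of a theorem of Calegari \cite{calegari10}, according to which homogeneous quasimorphisms on a group satisfying a law are homomorphisms. Here the law is $[x^n,y]=1$. Rotation numbers have also been read off from the boundaries of intersections of iterates of a disc in the work of Le Calvez and Yoccoz \cite{ly} on a single local homeomorphism.
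\end{rem}

\section{Centralizers of involutions and locally finite groups}\label{secinv}

We first apply Proposition \ref{propann} to centralizers.

\begin{lemma}\label{lemcent}
Let $G\le\Homeo(S^2)$, and let $s\in G$ be an involution with a fixed point. If $C_G(s)$ has finite exponent then it is finite.
\end{lemma}
\begin{proof}
Put $C=C_G(s)$. The fixed point set of $s$ is invariant under $C$.

Suppose first that $s$ preserves orientation. By (i) of Result \ref{resker}, $s$ has exactly two fixed points. The subgroup of $C^+$ fixing both of them has index at most $4$ in $C$, and it is finite by Proposition \ref{propann}.

Suppose now that $s$ reverses orientation. By (ii) of Result \ref{resker}, its fixed point set is a Jordan curve $\Gamma$. Let $C_0$ be the subgroup of $C^+$ preserving an orientation of $\Gamma$. Its index in $C$ is at most $4$. By (i) of Result \ref{resker}, $C_0$ acts faithfully on $\Gamma$. Identify $\Gamma$ with $\R/\Z$, and let $g\in C_0$ act on $(\R/\Z)\times\R$ by $(u,v)\mapsto(g(u),v)$. Adding the two ends, we obtain a faithful orientation-preserving action of $C_0$ on a sphere with two fixed points. By Proposition \ref{propann}, $C_0$ is finite.
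\end{proof}

The next lemma is a routine consequence of the list of finite rotation groups.

\begin{lemma}\label{lemlf}
An infinite locally finite subgroup $G$ of $\Homeo(S^2)$ preserves a pair of points, and it has an infinite locally cyclic normal subgroup of index at most $4$.
\end{lemma}
\begin{proof}
The group $G^+$ is infinite and locally finite, so it has a finite subgroup of order larger than $60$. By (iii) of Result \ref{resker}, this subgroup is cyclic or dihedral. Hence $G^+$ contains an element $a$ of order larger than $5$. Let $P$ and $Q$ be the fixed points of $a$.

For $g\in G$, the subgroup $\langle a,gag^{-1}\rangle$ of $G^+$ is finite. It is cyclic or dihedral, as ${\rm Alt}_4$, ${\rm Sym}_4$ and ${\rm Alt}_5$ have no elements of order larger than $5$. In such a group, all elements of order larger than $2$ lie in a single cyclic subgroup. By (i) of Result \ref{resker}, the non-trivial elements of this cyclic subgroup all have the same two fixed points. The fixed points of $gag^{-1}$ are $g(P)$ and $g(Q)$. Therefore $g$ preserves $\{P,Q\}$.

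Let $A$ be the subgroup of $G^+$ fixing both $P$ and $Q$. Then $A$ is normal in $G$ of index at most $4$, and in particular it is infinite. Its finitely generated subgroups are finite and fix a point, so they are cyclic by (iii) of Result \ref{resker}.
\end{proof}

\section{Proofs of Theorems \ref{thmA} and \ref{thmB}}\label{secproof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemma \ref{lemcent}, $C_G(s)$ is finite. Since $G$ is periodic, Result \ref{resshu} shows that $G$ is locally finite. In particular, $G$ is finite if it is finitely generated. If $G$ is infinite, then Case (ii) holds by Lemma \ref{lemlf}.
\end{proof}

An infinite locally cyclic periodic group contains elements of arbitrarily large order. So Case (ii) of Theorem \ref{thmB} never occurs for a group of finite exponent. This is used in the next two proofs.

\begin{proof}[Proof of Theorem \ref{thmA}]
Since $n$ is even, $G$ contains an involution. By (i) of Result \ref{resker}, this involution has a fixed point. Theorem \ref{thmB} applies and shows that $G$ is finite. By Result \ref{resker}, $G$ is conjugate to a subgroup of $SO(3)$.

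If $G$ is cyclic, or dihedral of order twice an odd number, then $|G|=n$. If $G$ is dihedral of order divisible by $4$, then $|G|=2n$. The groups ${\rm Alt}_4$, ${\rm Sym}_4$ and ${\rm Alt}_5$ have exponents $6$, $12$ and $30$, so $|G|=2n$ in these cases as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
By Theorem \ref{thmB}, no involution of $G$ has a fixed point. By (i) of Result \ref{resker}, $G^+$ then contains no involution, and so its exponent is odd.

Let $a$ be a non-trivial element of $G^+$. Its centralizer in $G^+$ preserves the pair of fixed points of $a$. An element of odd order cannot interchange two points, so the centralizer fixes both of them. By Proposition \ref{propann}, it is a finite cyclic group.

Finally, every finite subgroup of $G^+$ has odd order, and hence it is cyclic by (iii) of Result \ref{resker}. Thus two non-commuting elements of $G^+$ do not lie in a finite subgroup.
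\end{proof}

\section{Examples}\label{secex}

Case (ii) of Theorem \ref{thmB} does occur. Let $A$ be the group of all rotations of finite order about the vertical axis, and let $s$ be a half-turn about a horizontal axis. Then $G=A\rtimes\langle s\rangle$ is an infinite periodic subgroup of $SO(3)$, and $C_G(s)$ has order $4$.

The proof of Lemma \ref{lemmw} only uses that $f$, $a$ and $fa$ cover maps of finite order. Under this hypothesis alone, the constant $12$ cannot be replaced by $0$. Let the Fuchsian triangle group of type $(2,3,7)$ act on $(\R/\Z)\times\R$ through its usual action on the circle. Its standard generators have lifts $f,a,c$ with $f^2=a^3=c^7=fac=z$, and therefore
$$\tau(fa)-\tau(f)-\tau(a)=\frac67-\frac12-\frac13=\frac1{42}.$$
This explains why the proof of Proposition \ref{propann} takes a supremum over the whole group.

Theorem \ref{thmA} does not follow from the list of finite subgroups in Result \ref{resker}. For odd $m\geq665$, the free Burnside group $B(2,m)$ is infinite, while its finite subgroups and the centralizers of its non-trivial elements are cyclic; see \cite{adian}. The direct product of $B(2,m)$ with a group of order $2$ is then an infinite finitely generated group of exponent $2m$, all of whose finite subgroups are cyclic. It is Lemma \ref{lemcent} which prevents this product from embedding in $\Homeo^+(S^2)$.

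On the other hand, $B(2,m)$ itself has all the properties listed for $G^+$ in Corollary \ref{corC}. Whether it acts faithfully on $S^2$ by homeomorphisms is not decided by our arguments.

\begin{thebibliography}{99}

\bibitem{adian} S.I. Adian, \emph{The Burnside Problem and Identities in Groups}, Ergebnisse der Mathematik und ihrer Grenzgebiete 95, Springer, Berlin, 1979.

\bibitem{calegari04} D. Calegari, Circular groups, planar groups, and the Euler class, \emph{Geom. Topol. Monogr.} \textbf{7} (2004), 431--491.

\bibitem{calegari10} D. Calegari, Quasimorphisms and laws, \emph{Algebr. Geom. Topol.} \textbf{10} (2010), 215--217.

\bibitem{conejeros} J. Conejeros, On periodic groups of homeomorphisms of the $2$-dimensional sphere, \emph{Algebr. Geom. Topol.} \textbf{18} (2018), 4093--4107.

\bibitem{ck} A. Constantin and B. Kolev, The theorem of Ker\'ekj\'art\'o on periodic homeomorphisms of the disc and the sphere, \emph{Enseign. Math.} \textbf{40} (1994), 193--204.

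\bibitem{fisher} D. Fisher, Groups acting on manifolds: around the Zimmer program, in: \emph{Geometry, Rigidity, and Group Actions}, Univ. Chicago Press, Chicago, 2011, 72--157.

\bibitem{gl} N. Guelman and I. Liousse, Burnside problem for groups of homeomorphisms of compact surfaces, \emph{Bull. Braz. Math. Soc.} \textbf{48} (2017), 389--397.

\bibitem{hkr} S. Hurtado, A. Kocsard and F. Rodr\'iguez-Hertz, The Burnside problem for $\mathrm{Diff}_\omega(\mathbb{S}^2)$, \emph{Duke Math. J.} \textbf{169} (2020), 3261--3290.

\bibitem{ivanov} S.V. Ivanov, The free Burnside groups of sufficiently large exponents, \emph{Internat. J. Algebra Comput.} \textbf{4} (1994), 1--308.

\bibitem{kolev} B. Kolev, Sous-groupes compacts d'hom\'eomorphismes de la sph\`ere, \emph{Enseign. Math.} \textbf{52} (2006), 193--214.

\bibitem{ly} P. Le Calvez and J.-C. Yoccoz, Un th\'eor\`eme d'indice pour les hom\'eomorphismes du plan au voisinage d'un point fixe, \emph{Ann. of Math.} \textbf{146} (1997), 241--293.

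\bibitem{lysenok} I.G. Lysenok, Infinite Burnside groups of even exponent, \emph{Izv. Math.} \textbf{60} (1996), 453--654.

\bibitem{moise} E.E. Moise, \emph{Geometric Topology in Dimensions 2 and 3}, Graduate Texts in Mathematics 47, Springer, New York, 1977.

\bibitem{newman} M.H.A. Newman, \emph{Elements of the Topology of Plane Sets of Points}, 2nd ed., Cambridge Univ. Press, Cambridge, 1951.

\bibitem{seo} D. Seo, A note on the Burnside problem for homeomorphism groups of manifolds, arXiv:2604.15627, 2026.

\bibitem{shunkov} V.P. Shunkov, On periodic groups with an almost regular involution, \emph{Algebra and Logic} \textbf{11} (1972), 260--272.

\end{thebibliography}

\end{document}
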